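# Hamilton decompositions of sparse directed expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular digraph can be decomposed into directed Hamilton cycles whenever it expands and its small vertex sets span few arcs. The degree may be anything from a large constant to $n-1$. In particular, there is a constant $C$ such that every Eulerian orientation of an $(n,d,\lambda)$-graph with $d/\lambda\ge C$ has a Hamilton decomposition. This is a sparse version of Kelly's conjecture on regular tournaments. The theorem also covers pseudorandom digraphs of every degree, and contains the theorem of Kühn and Osthus on dense robust outexpanders.

## 1 Introduction

A *Hamilton decomposition* of a graph or digraph is a partition of its edges into Hamilton cycles, which in a digraph must be directed. The subject begins with Walecki's decomposition of complete graphs of odd order, and was long driven by Kelly's conjecture that every regular tournament has a Hamilton decomposition. Kühn and Osthus [13] proved this for large tournaments, by decomposing every regular robust outexpander of linear degree. Their argument uses the regularity lemma and is confined to dense digraphs.

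Among sparse graphs, the natural candidates are the random and pseudorandom ones. Kim and Wormald [11] showed that random regular graphs of fixed even degree at least four have Hamilton decompositions with high probability. An *$(n,d,\lambda)$-graph* is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. Krivelevich and Sudakov [12] conjectured that such a graph is Hamiltonian once $d/\lambda$ exceeds a constant, and this was proved by Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [7]. For polylogarithmic degree, a much smaller spectral gap suffices [5, 15].

The closest earlier work on sparse decompositions is approximate. Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [6] found $(1-\varepsilon)d/2$ edge-disjoint Hamilton cycles when $d/\lambda\ge C(\varepsilon)$, and conjectured that an exact decomposition exists for even $d$. For digraphs, Ferber, Kronenberg and Long [9] obtained approximate decompositions under a pseudorandomness condition which requires polylogarithmic degree.

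In this paper we obtain exact decompositions of digraphs, down to constant degree. For a digraph $G$, let $B(G)$ be the bipartite graph with vertices $v^+,v^-$ for each $v\in V(G)$, and an edge $u^+v^-$ for each arc $uv$. Let $\partial U$ be the number of edges of $B(G)$ with exactly one end in $U$, and let $e(P,Q)$ be the number of arcs from $P$ to $Q$.

**Definition 1.1.** An $n$-vertex digraph $G$ is an *$h$-expander* if $\partial U\ge h|U|$ for every set $U$ of at most $n$ vertices of $B(G)$. If $G$ is $d$-regular, it is *$(\theta,\sigma)$-dispersed* if $e(P,P)\le\theta d|P|$ whenever $|P|\le\sigma n$.

**Theorem 1.2.** *For every $\phi>0$ there is $\theta>0$ such that the following holds for every $\sigma>0$ and all $n\ge n_0(\phi,\sigma)$. Every $d$-regular $(\theta,\sigma)$-dispersed $\phi d$-expander on $n$ vertices has a Hamilton decomposition.*

The proof is outlined in Section 2.2. It uses neither the regularity lemma nor any earlier Hamiltonicity theorem.

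### 1.1 Applications

An *$(n,d,\lambda)$-digraph* is a $d$-regular digraph on $n$ vertices whose adjacency matrix has second singular value at most $\lambda$. For graphs and digraphs alike, the expander mixing lemma gives
$$\bigl|e(P,Q)-d|P||Q|/n\bigr|\le\lambda\sqrt{|P||Q|}.$$
Hence a regular spanning subdigraph of degree at least $d/2$ is $(\theta,\theta/4)$-dispersed when $d/\lambda\ge4/\theta$. Also $n>d/\lambda$, since the adjacency matrix has trace zero. Thus in the next two theorems only expansion needs checking. We write $U=P^+\cup Q^-$, so that $\partial U=d'|U|-2e(P,Q)$ in a $d'$-regular digraph.

**A sparse version of Kelly's conjecture.** Regular tournaments are the Eulerian orientations of complete graphs. The complete graph can be replaced by any good spectral expander.

**Theorem 1.3.** *There is $C>0$ such that every Eulerian orientation of an $(n,d,\lambda)$-graph with $d/\lambda\ge C$ has a Hamilton decomposition.*

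*Proof.* If $|U|\le n/2$, the mixing lemma gives $\partial U\ge(d/4-\lambda)|U|$. If $n/2<|U|\le n$, then one of $P\cap Q$, $P\setminus Q$, $Q\setminus P$ has at least $n/8$ vertices, and the complement of $P\cup Q$ is at least as large as $P\cap Q$. Edges inside $P\setminus Q$, inside $Q\setminus P$, or between $P\cap Q$ and that complement contribute to $\partial U$ however they are oriented. So $\partial U\ge dn/128-\lambda n$, and we may take $\phi=1/100$. ∎

Forgetting the orientation gives the statement conjectured in [6].

**Pseudorandom digraphs.** Here the decomposition survives the deletion of almost half the arcs at each vertex.

**Theorem 1.4.** *For every $\varepsilon>0$ there is $C>0$ such that, in an $(n,d,\lambda)$-digraph with $d/\lambda\ge C$, every regular spanning subdigraph of degree at least $(1/2+\varepsilon)d$ has a Hamilton decomposition.*

*Proof.* For $|U|\le n$, the mixing lemma gives $\partial U\ge(\varepsilon d-\lambda)|U|$. ∎

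Two disjoint complete digraphs inside a complete digraph show that $1/2$ cannot be lowered.

**Dense digraphs.** Let $G$ be $d$-regular with $d\ge an$, and let $0<\nu\le a/10$. Suppose that, whenever $an/4<|P|<(1-a/4)n$, at least $|P|+\nu n$ vertices have at least $\nu n$ inneighbours in $P$. This is the robust outexpansion condition of [13]. Let $|U|\le n$.

- If $|U|\le an$, then $\partial U\ge d|U|/2$.
- If $|P|$ and $|Q|$ differ by at least $\nu n/2$, then $\partial U\ge d\nu n/2$.
- Otherwise the condition applies to $P$ and gives $\partial U\ge\nu^2n^2/2$.

As $G$ is $(\theta,\theta a)$-dispersed for every $\theta$, Theorem 1.2 gives a new proof of the Kühn–Osthus theorem.

## 2 Preliminaries

### 2.1 Notation

Digraphs have no loops or parallel arcs, but may have opposite arcs. We identify the arcs of $G$ with the edges of $B(G)$. Unless stated otherwise, distances, balls and girth refer to the underlying undirected multigraph of $G$. A *zigzag* is a non-backtracking walk in $B(G)$. In $G$, it is a non-backtracking walk whose arcs alternate in direction. By König's theorem, a $d$-regular digraph is a union of $d$ one-regular digraphs, which we view as permutations. Logarithms are natural, and $\operatorname{polylog}n$ denotes a quantity bounded by a fixed power of $\log n$.

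### 2.2 Proof outline

In Section 3 we reduce Theorem 1.2 to the following case.

**Theorem 2.1.** *For all $c,\eta>0$ and large $n$, every $4$-regular $\eta$-expander $X$ with $n$ vertices and girth at least $c\log n$ has a Hamilton decomposition.*

We split $X$ in two rounds. First we colour its arcs red and blue so that each colour is $2$-regular. This round is flexible, because $B(X)$ has many short alternating cycles along which the colours can be swapped. Then we split each colour into two permutations. In $B(X)$ a colour is a union of even cycles, which we call *blocks*, and the only freedom in the second round is one binary choice per block. If there are just a few long blocks, there is almost no freedom.

The main idea is to make the blocks short. We plant a small structure $K$ in $X$ and colour the rest uniformly at random. A switching argument shows that a monochromatic path in $B(X)$ behaves like a random walk, so it soon runs into $K$. One part of $K$ is a permutation network, which closes each such path into a block of its own.

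We then make the binary choices independently. Consecutive arcs of a directed walk now nearly always depend on different choices, so the orbits of each permutation also behave like random walks. The Local Lemma gives an outcome in which every orbit enters a second part of $K$, which merges the orbits into one.

Linking structures made from sorting networks, and switches made from a cycle with paths attached, come from Hyde, Morrison, Müyesser and Pavez-Signé [10] and were used in [7]. Merging cycles along a chain of switches is close to the Hamilton routers of Bowtell, Montgomery, Müyesser and Pokrovskiy (see [15]).

### 2.3 Local Lemma and factors

We use the Local Lemma [1] in the following form, obtained by taking $x_E=2^{u_E}\mathbb P(E)$ in the usual asymmetric version.

**Lemma 2.2.** *In a finite family of events, let each $E$ have a weight $u_E\ge1$ and be mutually independent of the events outside a set $\Gamma(E)\ni E$. Suppose that $2^{u_E}\mathbb P(E)\le1/2$ and $\sum_{E'\in\Gamma(E)}2^{u_{E'}}\mathbb P(E')\le u_E/2$ for every $E$. Then with positive probability no event occurs. In particular, it suffices that $\sum_{E'\in\Gamma(E)}\mathbb P(E')\le1/4$ for every $E$.*

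**Lemma 2.3.** *Let $B$ be bipartite with classes of size $n$, let $0<a<1$, and let $f$ be an integer function with the same sum on both classes. If*
$$\sum_{v\in U}|f(v)-a\deg v|\le\min(a,1-a)\,\partial U$$
*whenever $|U|\le n$, then $B$ has a subgraph with degrees $f$.*

*Proof.* Give $v$ the supply $f(v)-a\deg v$ in the first class, and its negative in the second. The supplies sum to zero. By the max-flow min-cut theorem, they can be routed with at most $\min(a,1-a)$ on each edge. Adding this signed flow to the constant weight $a$ gives edge weights in $[0,1]$ with sum $f(v)$ at each $v$. Total unimodularity gives an integral solution. ∎

**Lemma 2.4.** *Let $X$ be a $D$-regular $\eta$-expander with $D\ge4$, let $s\ge4D/\eta$ be an integer, and suppose that $B=B(X)$ has girth greater than $2s+2$. Let $Y$ be a set of coloured edges, with at most two red and at most $D-2$ blue edges at each vertex of $B$. Suppose that every path in $B$ of length at most $2s+2$ between vertices incident with $Y$ lies in $Y$. Then $X$ has a $2$-regular subgraph containing the red edges and avoiding the blue ones.*

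*Proof.* At each vertex meeting at least two edges of $Y$, colour the remaining edges so that exactly two edges are red, and add them to $Y$. The new edges end at distinct new vertices. Every vertex now meets $0$, $1$ or $D$ edges of $Y$. Call those meeting one edge *leaves*. The non-backtracking walks of length $s$ in $B-Y$ from the leaves form disjoint trees, each with $D-1$ branches at its leaf.

We apply Lemma 2.3 to $B-Y$, with $a=2/D$ and with $f(v)$ equal to two minus the number of red edges at $v$. The quantity $|f(v)-a\deg v|$ is at most $1-2/D$ at leaves and zero elsewhere. So it suffices to show that, if $|U|\le n$ and $U$ contains $\ell$ leaves, then at least $(D-2)\ell/2$ edges of $B-Y$ leave $U$.

Suppose not, and let $U'$ consist of the vertices of $U$ not incident with $Y$. Then $\eta|U'|\le\partial U'\le2D\ell$. A branch contained in $U$ has at least $s$ vertices in $U'$, so at most $\ell/2$ of the leaves in $U$ have such a branch. Each other leaf in $U$ has an edge leaving $U$ in every branch. This gives at least $(D-1)\ell/2$ such edges, a contradiction. ∎

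## 3 Decomposing into expanders of degree four

The goal of this section is the following lemma.

**Lemma 3.1.** *For every $\phi>0$ there is $\theta>0$ such that, for every $\sigma>0$, there are $c,\eta>0$ with the following property. For large $n$, every $d$-regular $(\theta,\sigma)$-dispersed $\phi d$-expander with $n$ vertices and $4\mid d$ decomposes into $4$-regular $\eta$-expanders of girth at least $c\log n$.*

Call a digraph *$(c,\sigma)$-sparse* if its girth is at least $c\log n$ and $e(P,P)\le\frac32|P|$ whenever $|P|\le\sigma n$. We begin by finding sparse regular subgraphs. The use of the Local Lemma over connected sets follows Bilu and Linial [4], and its use to obtain large girth follows Benjamini, Fraczyk and Kun [3].

**Lemma 3.2.** *For every $\phi>0$ there is $k_0$ such that the following holds. Let $G$ be a $\phi d$-expander whose in- and outdegrees are within $\sqrt d$ of $d$, and let $\max(k_0,\log^{10}d)\le k\le d/2$. Let $M$ be a set of vertex-disjoint arcs outside $G$. Then there is $H\subseteq G$ such that $H\cup M$ is $k$-regular and, for all $U=P^+\cup Q^-$,*
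$$\Bigl|e_H(P,Q)-\frac kd e_G(P,Q)\Bigr|\le k^{0.8}|U|,\qquad\Bigl|\partial_HU-\frac kd\partial_GU\Bigr|\le3k^{0.8}|U|.\tag{1}$$
*Suppose also that $e_G(P,P)\le k^{-4}d|P|$ whenever $|P|\le\sigma n$, that $c\le1/(2\log3d)$, and that $n$ is large in terms of $d$ and $\sigma$. Then $H\cup M$ can be chosen $(c,\sigma)$-sparse.*

*Proof.* Form $G'$ by keeping each arc independently with probability $p=k'/d$, where $k'=k+k^{0.75}$. We avoid the following events, the last two only under the additional hypotheses.

1. The in- or outdegree of a given vertex differs from its mean by more than $k^{0.7}$.
2. For a given connected $U=P^+\cup Q^-$ in $B(G)$, the number $e_{G'}(P,Q)$ differs from its mean by more than $k^{0.7}|U|$.
3. A given cycle of length less than $c\log n$ in the underlying multigraph lies in $G'\cup M$.
4. A given tree on $u\le\sigma n$ vertices, together with $\lceil u/2\rceil$ further arcs of $G$ between its vertices, lies in $G'\cup M$.

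The *support* of an event is the set of vertices of $G$ it names, and $u_E$ is its size. We claim that the sum of $2^{u_E}\mathbb P(E)$ over events whose support contains a given vertex $v$ tends to zero as $k\to\infty$.

By Chernoff's bound, events of type 1 have probability at most $4\exp(-k^{0.4}/10)$, and those of type 2 at most $2\exp(-k^{0.4}|U|/10)$. At most $(2ed)^u$ connected sets of size $u$ contain a given vertex of $B(G)$. As $k\ge\log^{10}d$, the claim holds for these types.

For type 3, the ball of radius $c\log n$ about $v$ in $G\cup M$ has at most $\sigma n$ vertices. On this ball, the underlying multigraph of $G$ has an orientation with outdegrees at most $\lceil k^{-4}d\rceil\le2k^{-4}d$. Its adjacency matrix therefore has norm at most $2\sqrt{2k^{-4}d\cdot3d}$. Let $W$ be $p$ times this matrix, so that $\|W\|\le10/k$, and write $M$ also for the symmetric adjacency matrix of $M$. Cycles through $v$ with $\ell$ arcs of $G$ have at most $2\ell$ vertices. Their total probability is at most the $(v,v)$ entry of $(I+M)(W(I+M))^\ell$. They thus contribute at most $\sum_{\ell\ge1}4^\ell2^{\ell+1}(10/k)^\ell=O(1/k)$.

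For type 4, the expected degrees in the underlying multigraph of $G'\cup M$ are at most $5k$. So the trees on $u$ vertices through $v$ have total probability at most $(5ek)^u$. Given the tree, the further arcs contribute at most
$$\binom{k^{-4}du}{\lceil u/2\rceil}p^{\lceil u/2\rceil}\le(12k^{-3})^{u/2}.$$
The resulting sum is $O(k^{-1/2})$, which proves the claim.

Events with disjoint supports involve disjoint sets of arcs, except that an event of type 1 shares arcs with at most $3d$ others of type 1. So Lemma 2.2 applies. In the resulting $G'$, the estimate in 2 holds for all $U$, by summing over components. Under the additional hypotheses, $G'\cup M$ is sparse. Indeed, an overly dense set has an overly dense component, and this has a spanning tree containing all its arcs of $M$.

Now $G'$ is a $(\phi k/2)$-expander. Apply Lemma 2.3 to $B(G')$ with $a=k/k'$ and $f=k-\deg_M$. This is possible because $|f-a\deg|\le2k^{0.7}$ and $1-a\ge k^{-0.25}/2$. We obtain $H$, which differs from $G'$ in at most $2k^{0.75}$ edges at each vertex of $B(G)$. This gives (1). ∎

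The next lemma lets one expander absorb arbitrary $2$-regular digraphs.

**Lemma 3.3.** *Given $D\ge4$ and $\eta,\sigma>0$, there is $\eta'>0$ such that the following holds for each $c>0$ and large $n$. Inside a $(c,\sigma)$-sparse digraph, let $X$ be a $D$-regular $\eta$-expander, and let $F_1,F_2$ be $2$-regular spanning subgraphs with no arcs in $X$. Then $X$ has a $2$-regular subgraph $Z$ such that $F_1\cup Z$ and $F_2\cup(X-Z)$ are $\eta'$-expanders.*

*Proof.* Both digraphs will have degree at least four, so sparseness gives $\partial U\ge|U|$ when $|U|\le\sigma n$. Call $U$ *dangerous* if $\sigma n<|U|\le n$ and $\partial_{F_i}U<\eta'n$ for some $i$. A set is determined by its boundary in $B(F_i)$ and one bit for each of the $o(n)$ cycles of $B(F_i)$. There are therefore at most $e^{\delta n}$ dangerous sets, where $\delta\to0$ as $\eta'\to0$.

Let $s=\lceil4D/\eta\rceil$, and mark each edge of $B(X)$ independently with probability $1/2$. Let $Y$ consist of the marked edges with no other marked edge within distance $2s+2$ in $B(X)$. Colour $Y$ red and blue at random.

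The boundary in $X$ of a dangerous set contains $\Omega(n)$ edges far enough apart for their outcomes to be independent. Each lies in $Y$ with either specified colour with probability bounded away from zero. These bounds do not depend on $\eta'$. For small $\eta'$, Chernoff's bound and a union bound give an outcome in which every dangerous set has at least $\eta'n$ boundary edges of each colour. Now apply Lemma 2.4. ∎

We can now prove Lemma 3.1. Absorbing a small leftover into previously extracted subgraphs, as in Step 3, is a strategy also used by Ferber and Jain [8].

*Proof of Lemma 3.1.* Let $k_1$ be a multiple of four which is large in terms of $\phi$. Set
$$k_2=k_1^{100},\qquad d_0=k_2^{100},\qquad\theta=\frac1{2d_0},\qquad c=\frac1{2\log9d_0}.$$
Applying dispersion to the ends of one arc shows that $d\ge d_0$. We use Lemma 3.2 with $\phi/10$ throughout.

*Step 1.* While a part has degree $d>3d_0$, split it by Lemma 3.2, with $M=\emptyset$ and with $k$ the largest multiple of four not exceeding $d/2$. By (1), the parameters $\phi$ and $\theta$ of both new parts worsen by $O(d^{-0.2})$. These errors form a geometric series. It thus suffices to treat a $(\phi d/2)$-expander which is $(d_0^{-0.1},\sigma)$-dispersed, where $d_0\le d\le3d_0$.

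*Step 2.* While the remaining degree $d'$ is at least $d/k_2$, remove a sparse $k_2$-regular subgraph by Lemma 3.2. The remainder is always $(k_2^{-9},\sigma)$-dispersed. By (1), each removal lowers its ratio of expansion to degree by at most $6k_2^{0.8}/d'$, and these losses total $O(k_2^{-0.2}\log k_2)$. We obtain sparse $(\phi k_2/3)$-expanders $H_1,\dots,H_q$, where $q\ge d/(2k_2)$. The leftover has degree less than $d/k_2$ and divisible by four. Split it into $4$-regular digraphs and assign these to distinct $H_i$.

*Step 3.* Suppose that $Z$ is assigned to $H_i$. Greedily partition $Z$ into $15$ sets of vertex-disjoint arcs. For each of these sets $M$ in turn, apply Lemma 3.2 to what remains of $H_i$, with nominal degree $k_2$ and with $k=k_1$. The hypotheses hold because $H_i$ is sparse and its degrees drop by at most $15k_1$. We obtain $15$ sparse $k_1$-regular digraphs covering $Z$, and the remainder of $H_i$ is regular of degree $k_2+4-15k_1$.

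Every part is now a sparse regular $3$-expander whose degree is divisible by four and lies between $k_1$ and $k_2$.

*Step 4.* Let $H$ be such a part, and take a $2$-regular $F\subseteq H$. Lemma 3.3, applied to the $1$-expander $H-F$ with $F_1=F_2=F$, gives a $4$-regular expander $X\subseteq H$. Split $H-X$ into an even number of $2$-regular digraphs. Lemma 3.3 turns $X$ and any two of these into two $4$-regular expanders. Set one aside, and repeat with the other in place of $X$. There are at most $k_2$ repetitions, so the final expansion depends only on $\phi$ and $\sigma$. ∎

## 4 Random walks and embeddings

From now on $X$ is as in Theorem 2.1, $B=B(X)$, and $n$ is large. Set
$$g=\lceil c\log n\rceil,\quad j=\lceil\log\log n\rceil,\quad R=\lceil\log^{1/8}n\rceil,\quad s=\lceil\log^{1/4}n\rceil,\quad r=\lceil\log^{3/4}n\rceil,$$
$$T=4\lceil\log^2n\rceil,\qquad L=\lceil\exp(\log^{2/3}n)\rceil.$$
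Let $N$ be a power of two with $e^{\sqrt{\log n}}\le n/N<2e^{\sqrt{\log n}}$.

A ball of radius $o(\log n)$ is a tree. A *visit* of a walk to a ball is a maximal subwalk inside it. For a non-backtracking walk, each visit to such a ball is a path, and consecutive visits are at least $g/2$ steps apart.

A *colouring* of $X$ gives each vertex of $B$ two red and two blue edges. Orienting red edges from $V^+$ to $V^-$, and blue edges the other way, gives $B$ in- and outdegree two.

### 4.1 Bridges

We use three random walks, each viewed as a sequence of edges:

- the *directed walk* in $X$, with four choices at each step;
- the *zigzag walk* in $B$, with three choices;
- the *alternating walk*, which follows the orientation given by a colouring, with two choices.

Each is non-backtracking in $X$ and doubly stochastic, as is its time reversal. A *stage* of a directed or zigzag walk is any fixed number of steps, at least $T/2$. A stage of an alternating walk has $1+\mathrm{Bin}(2T,1/2)$ steps.

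**Lemma 4.1.** *After a stage, each of the $4n$ edges is the current edge with probability $(1\pm1/n)/4n$.*

*Proof.* By Cheeger's inequality, the second eigenvalue of $B$, which is the second singular value of $X$, is at most $4(1-\gamma)$ for some $\gamma=\gamma(\eta)>0$. This deals with directed walks.

If $A$ is the transition matrix of the alternating walk on vertices, then $(A+A^{\mathsf T})/2$ is that of the simple random walk on $B$. So, for $f\perp1$,
$$\|(I+A)f/2\|^2\le\tfrac12(\|f\|^2+\langle f,Af\rangle)\le(1-\gamma/2)\|f\|^2.$$
This deals with alternating walks.

For zigzag walks, let $A$ be the transition matrix on oriented edges, and let $\Pi$ project onto functions of the initial vertex. Put $f'=f-\Pi f$. Then $Af(xy)=\Pi f(y)-\frac13f'(yx)$, and the two terms are orthogonal. If $f$ sums to zero over the edges leaving each class of $B$, it follows that
$$\|Af\|^2=\|\Pi f\|^2+\tfrac19\|f'\|^2,\qquad\|\Pi Af\|\le(1-\gamma)\|\Pi f\|+\tfrac13\|f'\|.$$
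If $\|f'\|\ge\gamma\|f\|$, the first step contracts $f$ by a constant factor. Otherwise $\|\Pi Af\|\le(1-2\gamma/3)\|f\|$, and two steps contract it by a constant factor. ∎

A *bridge* from $e$ to $f$ consists of three stages of a walk from $e$, conditioned to end with $f$. Our bridges will have at most $7T$ steps. A position is *$t$-late* if it is at least $t$ steps from both ends, and *early* otherwise.

**Lemma 4.2.** *Let $1\le t\le g/4$.*

*(a) If a multiset $Y$ has at most $\Lambda$ edges within distance $t$ of any vertex, then the expected number of occurrences of $Y$ at $t$-late positions of a bridge is at most $T^2\Lambda2^{-t}$.*

*(b) Suppose a symmetric relation relates each edge to at most $\Lambda$ edges. The probability that a bridge has related edges at least $t$ positions apart, one of them $t$-late, is at most $T^3\Lambda2^{-t}$.*

*(c) Suppose a family of bridges has at most $\Lambda$ first and last edges within distance $t$ of any vertex. Then the expected total number of $t$-late occurrences of a given edge is at most $T^2\Lambda2^{-t}$.*

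*Proof.* Apply Lemma 4.1 to any one stage. Up to a factor $1+O(1/n)$, the other two have the law of unconditioned walks, forwards from $e$ or backwards from $f$. If the omitted stage is the middle one, these two walks are independent.

By girth, $t$ steps of an unconditioned walk end at any given edge with probability at most $2^{-t}$. For (a), condition on the walk $t$ steps earlier. For (b), any two positions lie in two stages. If they lie on the same unconditioned walk, condition on the one reached first. Otherwise use independence and the lateness of one of them. For (c), after $t$ steps the unconditioned walks put total mass $O(\Lambda2^{-t})$ on each edge, and doubly stochastic steps preserve this bound. Now sum over positions. ∎

### 4.2 Embedding

An embedding of a digraph $F$ in $X$ is *$\rho$-faithful* if any two vertices whose images are at distance at most $\rho$ are at that same distance in $F$. A *long path* is a directed path or zigzag with between $3T$ and $3T+3$ arcs. Its two ends may coincide.

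**Lemma 4.3.** *Let $F'$ have in- and outdegrees at most four, and be obtained from $F$ by adding long paths with ends in $F$ and disjoint sets of new internal vertices. Suppose that every ball of radius $\log n$ in $F$ has at most $\log^5n$ vertices. If $s\le\rho\le10^{12}s$, then every $1000\rho$-faithful embedding of $F$ extends to a $\rho$-faithful embedding of $F'$.*

*Proof.* Choose distinct unused arcs, of the correct directions, as the first and last arcs of the new paths. Complete them by independent bridges $W_i$ of the required kinds and lengths. Put $t=10\rho$, and call two edges *close* if they are within distance $\rho$. Each edge is close to at most $2^{t/2}$ edges. By faithfulness, only $\operatorname{polylog}n$ vertices of $F$ lie within distance $3t$ of any vertex.

We wish to avoid a $t$-late edge of $W_i$ being

- within distance $\rho$ of $F$;
- close to an edge of $W_i$ at least $t$ positions away; or
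- close to an edge of some other $W_{i'}$.

By Lemma 4.2(a) and (b), the first two events have probability at most $2^{-t/2}\operatorname{polylog}n$. The same bound holds for the sum over $i'$ of the probabilities that a late edge of $W_i$ is close to an early edge of $W_{i'}$: condition on the other bridges and use (a). It also holds for the sum over $i'$ of the probabilities that a late edge of $W_{i'}$ is close to any edge of $W_i$: condition on $W_i$ and use (c). So the events involving each $W_i$ have total probability $o(1)$, and Lemma 2.2 applies.

Suppose now that the images of $x$ and $y$ are within distance $\rho$. If one of them lies on a late edge, they lie on the same new path, at most $t+2$ steps apart. Otherwise both are within distance $t$ of $F$, and faithfulness on $F$ shows that they are within distance $4t+\rho$ in $F'$. In either case, a shortest path between them maps to a non-backtracking walk of length $o(\log n)$. This is the shortest path between their images, which proves both faithfulness and injectivity. ∎

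## 5 Linking structures

We now construct an abstract coloured digraph $F$ and embed it in $X$. All paths added in the construction are long paths. The basic cycles are closed zigzags with $2m=3T$ arcs, so $m$ is even.

### 5.1 Exchanges

A *red exchange* consists of an alternately coloured cycle $v_0v_1\dots v_{2m-1}$ of $B(F)$, with $v_0\in V^-$ and indices modulo $2m$, together with the following paths of $B(F)$:

- red paths joining $v_i$ to $v_{-i}$ for $2\le i<m$;
- blue paths joining $v_i$ to $v_{-i}$ for $1\le i<m$, and a blue path joining $v_0$ to $v_m$.

To *switch* the exchange is to swap the colours on its cycle. For each $i$, exactly one of $v_iv_{i+1}$ and $v_{-i}v_{-i-1}$ has a given colour. Thus, in either state, the blue edges form one cycle. The red edges form two paths from the *inputs* $v_0,v_m$ to the *outputs* $v_1,v_{-1}$, and switching swaps the outputs.

Beneš [2] constructed a network with $2N$ inputs and outputs, made of $O(\log N)$ layers of $N$ two-by-two switches, which can realise every permutation. Build it from red exchanges, using red paths of $B(F)$ as wires, and join its outputs in pairs by further such paths. Its $2N$ inputs are the *red ports*. Add one more red exchange, with each output joined to an input by a red path. Switching this exchange changes the number of red cycles by one.

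Do the same with the colours reversed. We call everything constructed so far the *network*. In $F$, each of its vertices is at present a source or a sink. We call the sinks *terminals*.

### 5.2 Junctions

Red arcs will eventually receive *labels* $1,2$, and blue arcs labels $3,4$. Write $\bar\alpha$ for the other label with the same colour as $\alpha$.

An *$\alpha$-junction* has vertices $x_i,y_i$ for $i\in\mathbb Z_m$, and a cycle in $B(F)$ formed by the arcs $x_iy_i$, labelled $\alpha$, and $x_iy_{i+1}$, labelled $\bar\alpha$. For $1\le i\le m-2$ it also has two directed paths from $y_i$ to $x_{i+1}$, one with each of these labels. To switch it is to swap the labels on its cycle.

The label using the arcs $x_iy_i$ forms the single arc $x_0y_0$ and a path from $x_1$ to $y_{m-1}$. As $m$ is even, the label using the arcs $x_iy_{i+1}$ forms paths from $x_0$ to $y_{m-1}$ and from $x_1$ to $y_0$. So switching swaps the outputs in both labels.

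For each $\alpha$, take a sequence of $\alpha$-junctions, two more than there are terminals. Add directed paths as follows.

- Join $y_{m-1}$ in each $\alpha$-junction to $x_1$ in the next, with label $\alpha$. This creates one path through all the $\alpha$-junctions, the *$\alpha$-rail*.
- Join $y_0,y_{m-1}$ in each $\alpha$-junction to $x_0,x_1$ in the next, with label $\bar\alpha$. This creates two *side tracks* with label $\bar\alpha$.
- Add a path with label $\alpha$ to the vertex $x_0$ of each $\alpha$-junction. One starts at each terminal, and one at the end of each of the two side tracks with label $\alpha$.

Give each labelled arc the colour of its label.

We must still ensure that these labels can be extended. In $B(F)$, the labelled arcs of one colour outside the junction cycles form paths with one or two edges, properly labelled. Close each of these into a cycle by a new *closing path* of the same colour, and extend the labels alternately around this even cycle. This completes $F$.

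### 5.3 Using the structure

Every vertex of $B(F)$ meets zero or two edges of each colour, except that a port meets one edge of its own colour. Choose one vertex on each basic cycle. There are at most $N\operatorname{polylog}n$ such vertices, so we can greedily map them to vertices of $X$ at mutual distance greater than $2\cdot10^{12}s$. The digraph $F$ arises from them in four rounds, adding the basic cycles, the other network paths, the directed paths, and the closing paths. Each round multiplies the maximum size of a ball of radius $\log n$ by $O(\log n)$.

Lemma 4.3 therefore gives a $2s$-faithful copy $K$ of $F$ in $X$. It has the following properties.

**(K1)** Every non-backtracking walk of length at most $2s$ between vertices of $K$ lies in $K$. A ball of radius $s$ meets $K$ in a subtree with at most $\log^5n$ vertices, or not at all.

**(K2)** No directed walk has three consecutive arcs on closing paths.

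For (K2), note that each arc of a closing path has an end which is a source or sink of $K$.

By (K1) and Lemma 2.4, the colouring of $K$ extends to a colouring of $X$. Given such a colouring, a *segment* is a nontrivial component of the red edges, or of the blue edges, of $B-E(K)$. It is either a cycle or a path between two ports of its colour. Recall that a *block* is a component of a whole colour class in $B$.

**Lemma 5.1.** *Given a colouring extending $K$, we can switch exchanges so that each block contains at most one segment, and the number of blocks of each colour has the parity of $n$.*

*Proof.* The path segments pair up the ports of each colour. Route each pair through the Beneš network to a pair of joined outputs. Then use the two extra exchanges to correct the parities. Switching an exchange of one colour changes neither the segments nor the number of blocks of the other colour. ∎

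Labelling each block alternately now gives four permutations, which we denote by their labels. The cycles of $\bar\alpha^{-1}\alpha$ correspond to the blocks of that colour. Hence Lemma 5.1 ensures that
$$\operatorname{sgn}\alpha=\operatorname{sgn}\bar\alpha.\tag{2}$$
The labelled cycles of $K$ are whole blocks, so the labelling can be chosen to agree with theirs.

**Lemma 5.2.** *Suppose that such a labelling satisfies (2), and that every cycle of every label contains an arc of $K$ which is not on a closing path. Then switching some junctions gives a Hamilton decomposition.*

*Proof.* A network arc ends at a terminal, and from each terminal or side track with label $\alpha$ the permutation $\alpha$ leads to the arc $x_0y_0$ of an $\alpha$-junction. So every cycle of $\alpha$ contains the $\alpha$-rail or such an arc.

For each cycle not containing the rail, switch one $\alpha$-junction whose arc $x_0y_0$ it contains. Each switch merges that cycle with the cycle containing the rail. This makes $\alpha$ a Hamilton cycle. In label $\bar\alpha$, these switches alter only the side tracks, so the first paragraph still applies to $\bar\alpha$.

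By (2), $\bar\alpha$ now has an odd number of cycles. Merging them in the same way uses an even number of $\bar\alpha$-junctions. The two side tracks with label $\alpha$ therefore join the same ends as before and together cover the same vertices, so $\alpha$ is still a Hamilton cycle. Treat the other colour in the same way. ∎

## 6 Random colourings

Let $\chi$ be a uniformly random colouring extending that of $K$. We show that its segments are short and rarely return close to themselves. Everything follows from a switching argument which compares colourings by reversing cycles. The same operation underlies the sampling of Eulerian orientations by Mihail and Winkler [14].

Call a set of edges *light* if at most $\log^6n$ of them lie within distance $30R$ of any vertex.

**Lemma 6.1.** *Let $Y\supseteq E(K)$ be light, and condition on any possible colouring of $Y$. Let $e_1,e_2\notin Y$ be edges at a vertex $x$ of $B$. Consider the zigzags with at most $R$ edges which start at $x$ with $e_1$ or $e_2$.*

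*(a) If none contains an edge of $Y$, then $\mathbb P(e_1\text{ is red})\le(1+2^{-R/2})\,\mathbb P(e_2\text{ is red})$.*

*(b) If all those containing an edge of $Y$ have the same first two edges, then $\mathbb P(e_1\text{ is red})\le3\,\mathbb P(e_2\text{ is red})$.*

*The same holds for blue.*

*Proof.* Let $\Omega_1$ be the set of colourings agreeing with the conditioning in which $e_1$ is red and $e_2$ is blue, and define $\Omega_2$ symmetrically. In each of these colourings, one of the two edges points away from $x$ and the other towards it. Give each alternating walk from the former to the latter its probability under three unconditioned stages. This weight depends only on the length of the walk. By Lemma 4.1, the total weight is $(1\pm1/n)/4n$.

Call such a walk *good* if it avoids $Y$ and repeats no edge. Apply Lemma 4.2(a) and (b) with $t=R$, using girth to exclude repetitions at nearby positions of the closed walk. In case (a), all but a fraction $2^{-R}\operatorname{polylog}n$ of the weight is good. In case (b), we must also exclude one specified step next to an end. This removes at most a further fraction $1/2+o(1)$.

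Swapping the colours on a good walk, and reversing the walk, gives a colouring in the other set together with a walk of the same weight. This map is injective. Comparing total weights gives the stated bounds for $|\Omega_1|/|\Omega_2|$. Adding the colourings in which both edges are red completes the proof. ∎

Suppose that (a) applies to all pairs of edges at $x$ outside $Y$. If $x$ meets exactly one edge of $Y$, each other edge has the same colour as it with probability $(1\pm2^{-R/2})/3$. If $x$ meets none, each edge has a given colour with probability $(1\pm2^{-R/2})/2$.

### 6.1 Excursions

An *excursion* from a ball is a monochromatic path in $B-E(K)$, of length between $g/2$ and $L$, with both ends in the ball.

**Lemma 6.2.** *With probability $1-o(1)$, no ball of radius $3r$ has $j$ edge-disjoint excursions.*

*Proof.*  If such a family exists, choose one of minimum total length, over all balls. Each member makes at most $j$ visits to any ball of radius $s$, as otherwise it would contain a shorter family by itself.

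Specify the ball and, for each excursion, its first edge, colour, length and last vertex. There are $n\cdot n^{o(j)}$ possibilities. Fix one, and reveal the excursions in turn, edge by edge. Let $h=\lfloor g/4\rfloor$. When $h$ steps of an excursion remain, by girth there is at most one zigzag $W$ which completes it. We may assume that $W$ and the revealed paths are edge-disjoint, avoid $E(K)$, and respect the bound on visits. Together with $K$ they then form a light set.

Consider a stretch of $W$ of length at most $s/2$, and the ball of radius $s$ about its first vertex. Apart from the visit containing this stretch, the ball contains at most $j^2$ visits and one subtree of $K$. Each is a subtree sharing no edge with the stretch, and so lies within distance $R$ of at most $2R+1$ of its vertices. As $j^2R=o(s)$, Lemma 6.1(a) applies at all but $o(h)$ steps of $W$. The conditional probability of following $W$ is therefore at most $(1/3+o(1))^{(1-o(1))h}\le2^{-h}$.

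The union bound is $n\cdot n^{o(j)}2^{-jh}=o(1)$. ∎

### 6.2 Reaching the linking structure

An *$\alpha$-walk* is a directed walk each of whose arcs either lies outside $K$, or lies on a closing path and has label $\alpha$. If it uses arcs outside $K$ exactly $k$ times, its *weight* is $w(W)=2^{-k}$. It is *admissible* if $\chi$ gives those arcs the colour of $\alpha$. Call any walk *thin* if it repeats no edge and makes at most $j$ visits to every ball of radius $s$.

**Lemma 6.3.** *Each of the following has expectation at most $n^{-2}$:*

*(a) the number of thin monochromatic zigzags with $L$ edges, all outside $K$;*

*(b) for each $\alpha$, the total weight of thin admissible $\alpha$-walks with $L$ arcs.*

*Proof.* Fix a first edge and a colour, say red, and condition on this edge being red. We grow a walk from it. In (a), follow the next red edge of $B$. In (b), at a vertex $v$ such that $v^+$ lies on a red cycle completed by a closing path, follow the arc labelled $\alpha$. At any other vertex, choose one of the two red outgoing arcs with a fair coin. The process *dies* when the walk ceases to be thin or of the required kind.

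It suffices to show that the process survives until it has $L$ edges with probability at most $n^{-4}$. Given its history, $\chi$ is uniform subject to the edges of the walk being red. We show that, from any live state, it dies within $5T$ steps with probability at least
$$p=3^{-R}N/(100n).$$
This is enough, as $pL/(5T)\gg\log n$.

*Reaching a clear position.* Consider the ball of radius $s$ about the current endpoint. It contains a subtree of $K$ and at most $j$ earlier visits. A surviving continuation of length $s/2$ shares no edge with those visits. By (K2), it shares at most two edges with the subtree. As in Lemma 6.2, all but $O(jR)$ of its vertices are at distance more than $30R$ from all of these. Stop at the first such vertex. Let $e$ be the current edge, and let $Y$ consist of $E(K)$ and the walk so far.

*Choosing targets.* In (a), take the $N$ red ports which are vertices $v_0$ of their exchanges. Each meets three edges of $K$, and its fourth edge $f$ is necessarily red. In (b), take $N$ sources lying internally on red network paths, and one arc $f$ entering each. In both cases, the process dies just after arriving at a target along $f$. Since $L8^{s+1}=o(N)$, at least $N/2$ targets are at distance greater than $s$ from the walk so far.

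For each such target, consider a bridge from $e$ to $f$, zigzag in (a) and directed in (b). Use the same length $\ell\le3T+1$ for all targets. By Lemma 4.2 with $t=20R$, with probability $1-o(1)$ no late edge is within distance $R+1$ of $Y$, or of an edge at least $t$ positions away. Call such a bridge *good*.

*Following a good bridge.* The revealed set stays light as we follow it. We check that Lemma 6.1(a) applies to the possible next edges. At the early positions near $e$, this holds by our choice of stopping time. At late positions, it holds because the bridge is good. At the early positions near $f$, the only possible obstruction is $K$, and by (K1) it can be reached only through $f$.

In (b), even this is no obstruction. The target is a source of $K$, so reaching an edge of $K$ would require $f$ followed by an outgoing arc, which no zigzag contains. Thus each step has probability at least $(1-2^{-R/2})/4$.

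In (a), each step except the last $R$ has probability at least $(1-2^{-R/2})/3$. The final step is forced. At each remaining step Lemma 6.1(b) applies, and gives probability at least $1/7$.

Put $k=3$ in (a) and $k=4$ in (b). Ignoring earlier deaths, which only help, each good bridge is followed with probability at least $\frac123^{-R}k^{-\ell}$. By Lemma 4.1, each target has at least $(1-o(1))k^\ell/4n$ good bridges. Distinct bridges give disjoint events, and summing their probabilities gives at least $p$. ∎

## 7 Proof of Theorem 1.2

We first complete the case of degree four.

*Proof of Theorem 2.1.* By Lemmas 6.2 and 6.3 and Markov's inequality, we can fix $\chi$ with the following properties.

**(P1)** No ball of radius $3r$ has $j$ edge-disjoint excursions.

**(P2)** Every segment has at most $L$ edges.

**(P3)** For each $\alpha$, the thin admissible $\alpha$-walks with $L$ arcs have total weight at most $1/n$.

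For (P2), note that a longer segment would contain a path with $L$ edges, which is thin by (P1).

Call an arc outside $K$ *entangled* if some directed path with at most $r$ arcs contains it and another arc of the same segment. If a ball of radius $3r$ contains that directed path, the two arcs belong to different visits of the segment, since the ball is a tree and visits are zigzags. A segment with $k$ visits supplies $k-1$ edge-disjoint excursions. Hence (P1) and (P2) give the following.

**(P4)** At most $12jr\le\log n$ entangled arcs lie within distance $r$ of any vertex.

**(P5)** On a directed path with at most $r$ arcs, fewer than $j$ arcs lie in a segment already used by the path.

Switch the exchanges as in Lemma 5.1. Keep the labels of $K$, and label every other block in one of its two ways, independently and uniformly at random. Distinct segments receive independent labellings.

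*Bad walks.* Call an admissible $\alpha$-walk *returning* if it has more than $r$ and at most $3L$ arcs, and its first and last arcs

- lie in the same segment,
- are within distance $2s$, or
- are both entangled.

Call it *bad* if it is a minimal returning walk, or if it is thin, has $L$ arcs, and uses no segment twice. For each bad $\alpha$-walk $W$, let $E_W$ be the event that all its arcs have label $\alpha$.

Consider an admissible $\alpha$-walk with at most $3L$ arcs and no returning subwalk. It is thin, any two of its arcs in the same segment are entangled, and all its entangled arcs lie within $r$ consecutive positions. This has two consequences.

First, if it has $3L$ arcs, it contains a bad walk of the second kind. So every admissible $\alpha$-walk with $3L$ arcs contains a bad walk. If no $E_W$ occurs, then no cycle with label $\alpha$ is an $\alpha$-walk, since we could traverse it repeatedly. The hypothesis of Lemma 5.2 then holds, and we are done.

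Second, apply the observation to a minimal returning walk $W$ with its last arc deleted. Together with (P5), it gives $\mathbb P(E_W)\le2^jw(W)$. For bad walks of the second kind, $\mathbb P(E_W)=w(W)$.

*Avoiding the bad walks.* Fix $\alpha$ and an arc $e$ outside $K$. We bound the total weight of returning $\alpha$-walks through $e$. At each vertex, the admissible outgoing arcs have total weight at most one, as do the admissible incoming arcs.

There are at most $9L^2$ choices for the numbers of arcs before and after $e$. One of these numbers is at least $h=\lceil r/2\rceil$, and by symmetry we assume it is the latter. The choices for all but the last $h$ arcs have total weight at most one. Given those arcs, (P2) and (P4) leave at most
$$L+2\cdot8^{2s+2}+\log n\le2L$$
possibilities for the last arc. By girth, each determines the last $h$ arcs. By (K1) and (K2), at least half of these lie outside $K$, so their weight is at most $2^{-r/4}$. The total weight is therefore at most $18L^32^{-r/4}$.

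Sum over the at most $L$ arcs of a segment and the two labels of its colour, and use (P3). The events which depend on any one block have total probability at most
$$36\cdot2^jL^42^{-r/4}+2/n=o(1/L).$$
Each event depends on at most $3L$ blocks. By Lemma 2.2, there is a labelling for which no $E_W$ occurs. ∎

It remains to remove the divisibility assumption in Lemma 3.1.

*Proof of Theorem 1.2.* Lemma 3.1 and Theorem 2.1 prove the theorem when $4\mid d$. Let $\theta'$ be the value this gives for $\phi/2$, and take $\theta\le\theta'/2$ sufficiently small in terms of $\phi$. Dispersion forces $d\ge1/(2\theta)$. So deleting any three or fewer arc-disjoint permutations from our digraph $G$ leaves a regular digraph satisfying the hypotheses with $\phi/2$ and $\theta'$.

Let $a\in\{0,1,2,3\}$ be congruent to $d$ modulo four. Delete $a$ arbitrary arc-disjoint permutations from $G$ and decompose the remainder. This gives at least $a$ arc-disjoint Hamilton cycles. Now delete $a$ of these Hamilton cycles from $G$ instead, and decompose the remainder. ∎

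## 8 Concluding remarks

Dispersion is used only in Section 3, to obtain large girth and to control small sets. Our argument does not show whether it can be omitted, that is, whether every $d$-regular $\phi d$-expander with $d\ge d_0(\phi)$ has a directed Hamilton decomposition. Such a digraph need not have any regular spanning subgraph of degree four and logarithmic girth, so a different reduction would be needed.

Theorem 2.1 has no analogue in degree two without a parity condition. The product of the signs of the two permutations is then determined by the digraph, and a Hamilton decomposition requires it to be $+1$. We do not know whether Theorem 2.1 holds in degree three.
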